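\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\setlist[enumerate]{label=$(\roman*)$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rank}
\newcommand{\HHom}{\mathscr{H}\!\mathit{om}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\LL}{\mathbf{L}}
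\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ext}{\textstyle\bigwedge}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \textit{#2}\par\nopagebreak}

\begin{document}
\title{Hodge modules and Saito vanishing for $\mathbf{Q}$-schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Saito's theory of mixed Hodge modules from varieties to excellent schemes of equal characteristic zero. The resulting categories have the six operations and weights. On regular schemes their objects carry a Hodge filtration by coherent sheaves, and we prove Saito's vanishing theorem for this filtration. The lowest piece of the constant Hodge module gives back Murayama's relative Kodaira vanishing theorem. The proof rests on showing that every Hodge module becomes non-characteristic at a finite stage of N\'eron--Popescu desingularization.

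As applications, we prove the Akizuki--Nakano and Steenbrink vanishing theorems over formal power series rings and affinoid algebras, construct the Hodge filtration on local cohomology for excellent regular $\mathbf{Q}$-algebras, and extend the Kebekus--Schnell theorem on differential forms to excellent schemes with rational singularities.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Saito's vanishing theorem \cite[Proposition 2.33]{Sai90} states that the graded de Rham complex of a mixed Hodge module on a complex projective variety has no higher cohomology after an ample twist. The theorems of Kodaira, Akizuki--Nakano, and Koll\'ar are special cases. Together with the formalism around it, this theorem underlies much recent work on singularities, including Hodge ideals, the Hodge filtration on local cohomology, and extension theorems for differential forms \cite{MP19,MP22,KS21}.

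Questions about singularities lead quickly to schemes that are not of finite type over a field, such as schemes over complete local rings or affinoid algebras. Murayama \cite{Mur21} proved the Kawamata--Viehweg vanishing and Koll\'ar injectivity theorems for such schemes in equal characteristic zero. These are the consequences of Hodge theory that involve only the canonical sheaf. Our goal is to make the Hodge theory itself available, with coefficients and with all steps of the Hodge filtration.

\medskip
Fix a subfield $k\subseteq\CC$. All schemes below are separated Noetherian $k$-schemes, so the choice $k=\QQ$ imposes only equal characteristic zero. For $V$ of finite type over $k$, let $\MHM(V)$ be Saito's category of mixed Hodge modules with $k$-structure \cite[1.8(ii)]{Sai91}, which is the usual category when $k=\CC$. For any scheme $X$, set
\[
 D(X)=\varinjlim_{X\to V}D^b\MHM(V),
\]
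where $V$ runs over schemes of finite type over $k$. The functors $f^*$, $f_!$, and $\otimes$ pass to this colimit. The perverse $t$-structure, purity, and the Hodge filtration do not pass to it formally, because pullback preserves none of them. Our first two results construct these structures.

\begin{alphthm}\label{thm:A}
Let $X$ be an excellent scheme with a dimension function $\delta$.
\begin{enumerate}
\item On schemes of finite type over $X$, the functors $f^*$, $f_!$, and $M\otimes-$ have right adjoints $f_*$, $f^!$, and $\HHom(M,-)$.
\item $D(X)$ has a bounded perverse $t$-structure. Every object of its heart $\MHM(X)$ has finite length. The simple objects correspond to pairs consisting of a point $x\in X$ and a simple object of $\MHM(\Spec\kappa(x))$.
\item Every object of $\MHM(X)$ has a unique finite weight filtration with pure graded pieces. Morphisms are strict for it, and pure objects are semisimple. If $X$ is regular and connected, then $\QQ_X[\delta(X)]$ lies in $\MHM(X)$ and is pure.
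\item Let $f\colon X'\to X$ be of finite type. Then $f^*$ and $f_!$ do not increase weights, and $f_*$ and $f^!$ do not decrease them. If $f$ is affine, then $f_*$ is right $t$-exact. If $f$ is proper and $M\in\MHM(X')$ is pure, then $f_*M\simeq\bigoplus_iH^i(f_*M)[-i]$, and the first Chern class of any $f$-ample invertible sheaf induces isomorphisms $H^{-i}(f_*M)\simeq H^i(f_*M)(i)$.
\end{enumerate}
\end{alphthm}

\begin{alphthm}\label{thm:B}
Let $X$ be a connected excellent regular scheme. There is a faithful exact functor sending $M\in\MHM(X)$ to a quasi-coherent sheaf $\sM$ with an integrable connection $\nabla\colon\sM\to\Omega_{X/k}\otimes\sM$ and an exhaustive increasing filtration $F_\bullet\sM$, with the following properties.
\begin{enumerate}
\item The sheaves $F_p\sM$ are coherent, vanish for $p\ll0$, are exact in $M$, and satisfy $\nabla F_p\sM\subseteq\Omega_{X/k}\otimes F_{p+1}\sM$.
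\item The functor commutes with pullback along regular morphisms and agrees with Saito's on smooth varieties. It sends $\QQ_X[\delta(X)]$ to $(\cO_X,d)$, with $\gr^F_0\cO_X=\cO_X$.
\item If $\iota\colon Z\to X$ is a closed immersion, then $H^q(\iota_*\iota^!M)$ is sent to the local cohomology sheaf $\sH^q_Z(\sM)$.
\item Let $f\colon X\to Y$ be smooth and projective of relative dimension $r$, with $Y$ affine, connected, excellent, and regular. Then the $p$-th step of the Hodge filtration of $H^q(f_*M)$ is
\[
 R^{q+r}f_*\bigl(F_p\sM\to\Omega_{X/Y}\otimes F_{p+1}\sM\to\cdots\to\Omega^r_{X/Y}\otimes F_{p+r}\sM\bigr).
\]
\end{enumerate}
\end{alphthm}

De Rham complexes always start in degree $0$ in this paper. We write
\[
 K_p(M)=\bigl(\gr^F_p\sM\to\Omega_{X/k}\otimes\gr^F_{p+1}\sM\to\Omega^2_{X/k}\otimes\gr^F_{p+2}\sM\to\cdots\bigr)
\]
for the graded de Rham complex. The sheaf $\Omega_{X/k}$ is flat but usually has infinite rank. Over a power series ring or a Tate algebra one prefers continuous differentials, which have finite rank. Both choices are \textsl{Jacobian modules} $\Omega$ in the sense of Definition \ref{def:jac}. Each Jacobian module on the base gives a sheaf $\Omega_X$ on $X$, and we write $K_p(M,\Omega_X)$ for the corresponding complex. Our main result is the following vanishing theorem.

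\begin{alphthm}\label{thm:C}
Let $f\colon X\to Y$ be a projective morphism of excellent schemes, with $X$ regular and connected. Let $\sL$ be an $f$-ample invertible sheaf, let $M\in\MHM(X)$, and let $p$ be an integer.
\begin{enumerate}
\item For $y\in Y$, set $X_y=X\times_Y\Spec\cO_{Y,y}$. Then
\[
 H^q_{f^{-1}(y)}\bigl(X_y,K_p(M)\otimes\sL^{-1}\bigr)=0\quad\text{for all }q<\dim X_y.
\]
\item If $Y$ has a dualizing complex, $\omega_X$ is the induced canonical sheaf, and $F_{p-1}\sM=0$, then
\[
 R^qf_*(\omega_X\otimes F_p\sM\otimes\sL)=0\quad\text{for all }q>0.
\]
\item If $Y$ is of finite type over an excellent regular domain with a finitely generated Jacobian module, then
\[
 R^qf_*\bigl(K_p(M,\Omega_X)\otimes\sL\bigr)=0\quad\text{for all }q>\rk\Omega_X.
\]
\end{enumerate}
\end{alphthm}

The support of $M$ may have arbitrary singularities. For constant $M$, part $(ii)$ is the relative Kodaira vanishing theorem of \cite[Theorem B]{Mur21} for regular $X$, and parts $(i)$ and $(iii)$ are Akizuki--Nakano vanishing theorems.

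Extending a sheaf theory by a colimit is a familiar idea. Saito used it over finitely generated fields \cite[1.9]{Sai91}, and Tubach used it for Nori motives on $\QQ$-schemes \cite{Tub}. Ruimy and Tubach \cite{RT} constructed the six operations and the perverse $t$-structure for Nori motives on finite-dimensional excellent $\QQ$-schemes. Theorem \ref{thm:A}$(i)$ and the existence of the $t$-structure are thus analogues of known results. The passage from regular to general schemes follows the usual pattern of finiteness through resolution \cite{ILO14} and gluing \cite{BBD,Bon14}. To our knowledge, the coherent Hodge filtration and its vanishing theorem are new, already over $\CC[[x_1,\dots,x_n]]$. We stress that each of our objects is pulled back from a variety, along a morphism that need not be flat or of finite type. Over rings of holomorphic functions, we do not claim to recover all analytic Hodge modules.

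\subsection*{Outline of proof}
Following an idea of Panin \cite{Pan03}, Murayama approximates a morphism by morphisms of varieties. His approximations need not be smooth, so he resolves them and passes to a Zariski--Riemann space, which has the same cohomology of the structure sheaf. The rest of the Hodge filtration changes under blowups, and we need approximations that preserve it.
\begin{enumerate}[label=$(\textup{\Roman*})$]
\item We work over a regular affine base $S$, which is a limit of smooth varieties $S_\lambda$ by Popescu's theorem \cite{Pop86}. A regular $S$-scheme then descends to a smooth variety over $S_\lambda$ that is transversal to $S$ (Lemma \ref{lem:regular}). Lyu uses a related descent of regularity to prove Kodaira vanishing over valuation rings \cite[Theorem 10.1.1]{Lyu}.
\item We resolve singularities over $S$, before descending. This shows that $S\to S_\lambda$ is non-characteristic for any given Hodge module once $\lambda$ is large (Theorem \ref{thm:transversal}).
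\item From that stage on, the transition morphisms preserve direct images, perversity, weights, and the Hodge filtration. Gluing and completion then give Theorems \ref{thm:A} and \ref{thm:B}.
\item The graded de Rham complexes do not stabilize, because $\dim S_\lambda$ grows. We compare them with the complex on one model by a Koszul filtration, and obtain Theorem \ref{thm:C} by induction on $p$.
\end{enumerate}

\subsection*{Applications}
In \S\ref{sec:app} we prove the following.
\begin{enumerate}[label=(\arabic*)]
\item The logarithmic Akizuki--Nakano and Steenbrink vanishing theorems hold over formal power series rings and affinoid algebras of characteristic zero (Corollary \ref{cor:nakano}).
\item Local cohomology modules of excellent regular $\QQ$-algebras have a canonical filtration by finitely generated submodules, extending the one studied in \cite{MP22}. They also have finitely many associated primes, which Murayama proved in finite Krull dimension \cite[Theorem B]{Mur25} (Corollary \ref{cor:lc}).
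\item On an excellent $\QQ$-scheme with rational singularities, differential forms of every degree extend from the regular locus to a projective resolution (Theorem \ref{thm:ext}).
\end{enumerate}

\subsection*{Notation}
A \textsl{variety} is a separated scheme of finite type over $k$. A \textsl{dimension function} is an integer-valued function that drops by one under each immediate specialization. It induces one on schemes of finite type by $\delta(x)=\delta(f(x))+\operatorname{trdeg}_{\kappa(f(x))}\kappa(x)$. If $X$ is irreducible, then $\delta(X)$ is the value at its generic point. On a connected scheme any two dimension functions differ by a constant, and changing $\delta$ only shifts the $t$-structure. Regular schemes have the dimension function $-\dim\cO_{X,x}$.

\section{Preliminaries}

\subsection{Hodge modules on varieties}
We use the following results of Saito \cite{Sai88,Sai90}; see \cite{Sai91} for $k$-structures. The assertions about filtrations and coherent cohomology can be checked after extending scalars to $\CC$.
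\begin{enumerate}[label=(H\arabic*)]
\item The categories $D^b\MHM(V)$ have the six operations and a duality $\DD$, with the usual base change and projection formulas and localization triangles. The forgetful functor to constructible complexes on $V(\CC)$ is conservative, is perverse $t$-exact, and commutes with these operations.
\item Theorem \ref{thm:A} holds for varieties. A complex $M$ has weights $\le w$ (resp.\ $\ge w$) when each $H^iM$ has weights $\le w+i$ (resp.\ $\ge w+i$). There are no nonzero morphisms from complexes of weights $\le w$ to complexes of weights $>w$.
\item On a smooth connected $V$, an object $M\in\MHM(V)$ has an underlying filtered left $\mathscr D$-module $(\sM,F)$ with the properties in Theorem \ref{thm:B}, and a characteristic variety $\Char(M)=\Char(\DD M)\subseteq T^*V$. Let $v\colon V'\to V$ be a morphism of smooth connected varieties, and set $e=\dim V'-\dim V$. Suppose $v$ is \textsl{non-characteristic}: no nonzero covector in $\Char(M)$ pulls back to zero. Then
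\begin{itemize}
\item $v^*M[e]$ lies in $\MHM(V')$, and $v^*M(e)[2e]\to v^!M$ is an isomorphism;
\item every covector in $\Char(v^*M)$ is the pullback of one in $\Char(M)$;
\item the filtered module of $v^*M[e]$ is the $\cO$-module pullback of $(\sM,F)$, compatibly with composition, and each $\gr^F_p\sM$ is Tor-independent of $\cO_{V'}$.
\end{itemize}
\item For $V$ smooth of dimension $n$, the complexes $\gr^F_p\DR(M)=K_p(M)[n]$ lie in degrees $\le0$. Up to reindexing $p$, they extend to functors on $D^b\MHM$ of arbitrary varieties, and these commute with duality and with projective direct images. If $V$ is projective, $\sL$ is ample, and $M\in\MHM(V)$, then $H^q(V,\gr^F_p\DR(M)\otimes\sL)=0$ for $q>0$.
\end{enumerate}
For (H3), see \cite[Proposition 5.4.13]{KS90}, \cite[Lemma 2.25]{Sai90}, and \cite[\S4]{KS21}. The graph of $v$ reduces the filtered assertions to restriction to a non-characteristic hypersurface $t=0$. There $t$ is a nonzerodivisor on $\gr^F\sM$, since this sheaf is Cohen--Macaulay on $T^*V$ and no component of its support lies over the hypersurface. For a complex, $\Char$ denotes the union of the characteristic varieties of its cohomology modules.

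We need the relative form of (H4), and include a proof for convenience.

\begin{lemma}\label{lem:relsaito}
Let $f\colon V\to W$ be a projective morphism of varieties, let $\sL$ be $f$-ample, and let $M\in\MHM(V)$. Then $R^qf_*(\gr^F_p\DR(M)\otimes\sL)=0$ for $q>0$.
\end{lemma}
\begin{proof}
We may assume that $k=\CC$ and $W=\bA^l$. Choose sections $s_0,\dots,s_N$ generating some $\sL^{\otimes m}$. Extracting their $m$-th roots gives a finite morphism $\pi\colon V'\to V$ with $V=V'/\mu_m^{N+1}$, and a finite morphism $\phi\colon V'\to\PP^N\times\bA^l$ with $\phi^*\cO(1)=\pi^*\sL$. Taking invariants shows that $M$ is a direct summand of $\pi_*H^0\pi^*M$. By (H4), it therefore suffices to treat $\phi_*H^0\pi^*M$ and $\cO(1)$. Extend this module to $\PP^N\times\PP^l$, and apply (H4) to $\cO(1,b)$. For $b\gg0$, Serre's theorems give the claim.
\end{proof}

\subsection{The categories $D(X)$}
Every scheme is a cofiltered limit of varieties with affine transition morphisms \cite[Appendix C]{TT90}, and any such presentation computes the $2$-colimit $D(X)$. Hence $D$ takes cofiltered limits with affine transition morphisms to colimits. Each $D(X)$ is triangulated and equals $D(X_{\mathrm{red}})$.

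Morphisms of finite type descend to a finite stage \cite[\S8]{EGA}, so base change in (H1) defines $f_!$. The base change and projection formulas pass to the colimit. So do the triangle $j_!j^*\to\mathrm{id}\to i_!i^*$ and the adjunctions $(j_!,j^*)$ for open immersions, $(f^*,f_!)$ for proper morphisms, and $(p_!,p^*(n)[2n])$ for $p\colon\bA^n_X\to X$.

An object is \textsl{lisse} if it is pulled back from a complex on a smooth variety whose cohomology modules are variations of mixed Hodge structure. Lisse objects are dualizable. If $X$ is integral, every $M\in D(X)$ is lisse on a nonempty open subset. Indeed, $M$ comes from a variety stratified by smooth subvarieties on which it is lisse, and a nonempty open subset of $X$ maps into one stratum.

\begin{lemma}\label{lem:generate}
If $X$ is excellent, then $D(X)$ is generated as a triangulated category by objects $\pi_*j_!L$ of the following form: $\pi\colon Y\to X$ is projective, $Y$ is regular and connected, $j$ is the inclusion of the complement of a simple normal crossings divisor, $\pi\circ j$ is an immersion, and $L$ is lisse.
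\end{lemma}
\begin{proof}
We may assume that $X$ is reduced. Given $M$, choose a nonempty connected regular open subset $U$ on which it is lisse. By \cite{Tem08,Tem18}, its closure has a projective resolution $Y$ that is an isomorphism over $U$ and in which $Y-U$ is a simple normal crossings divisor. The cone of $\pi_*j_!(M|_U)\to M$ comes from $X-U$. We conclude by Noetherian induction.
\end{proof}

\part{Hodge modules}

\section{Transversal approximation}

\begin{setup}\label{setup}
Let $A$ be an excellent regular domain over $k$, and give $S=\Spec A$ the dimension function with $\delta(S)=0$. By Popescu's theorem, the morphisms $u_\lambda\colon S\to S_\lambda$ to smooth connected affine varieties form a cofiltered category with limit $S$. We write $\mu\ge\lambda$ when a transition morphism $v\colon S_\mu\to S_\lambda$ is given, and set $d_\lambda=\dim S_\lambda$. Base changes of $u_\lambda$ and $v$ are denoted by $u$ and $v$.

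Let $a\colon X\to S$ be of finite type and let $M\in D(X)$. For large $\lambda$, there are \textsl{models} $a\colon X_\lambda\to S_\lambda$ and $M_\lambda\in D(X_\lambda)$, compatible with pullback. Any two choices become isomorphic after enlarging $\lambda$. A statement holds \textsl{near $S$} if it holds over an open neighborhood of $u_\lambda(S)$. For large $\mu$, the morphism $S_\mu\to S_\lambda$ factors through any given such neighborhood. An equality of morphisms near $S$ is therefore an equality in $D(X)$.
\end{setup}

\subsection{Approximating regular schemes}

\begin{definition}\label{def:jac}
A \textsl{Jacobian module} for $A$ is a flat $A$-module $\Omega$ with a linear map $\Omega_{A/k}\to\Omega$ such that $d\colon\fm_s/\fm_s^2\to\Omega\otimes\kappa(s)$ is injective for all $s\in S$. For $X$ of finite type over $S$, we define $\Omega_X$ to be the pushout of $\Omega_{X/k}\leftarrow a^*\Omega_{A/k}\to a^*\Omega$, and set $\Omega^p_X=\ext^p\Omega_X$.
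\end{definition}

The module $\Omega_{A/k}$ is Jacobian, since it is flat by Popescu's theorem and the fields $\kappa(s)$ are separable over $k$. In this case $\Omega_X=\Omega_{X/k}$. If $A$ is $K[[x_1,\dots,x_r]]$ or a Tate algebra $K\langle x_1,\dots,x_r\rangle$ over a field $K\supseteq k$, then $\bigoplus A\,dx_i$ is Jacobian. Indeed, Noether normalization and separability show that the cokernel of $\fm_s/\fm_s^2\to\kappa(s)^r$ has dimension $\dim\overline{\{s\}}=r-\dim\cO_{S,s}$.

Fix a Jacobian module $\Omega$. Since $X=X_\lambda\times_{S_\lambda}S$, there is an exact sequence
\begin{equation}\label{eq:cotangent}
 a^*u^*\Omega_{S_\lambda/k}\longrightarrow u^*\Omega_{X_\lambda/k}\oplus a^*\Omega\longrightarrow\Omega_X\longrightarrow0,
\end{equation}
whose first map is $\xi\mapsto(a^*\xi,-u^*\xi)$.

\begin{lemma}\label{lem:regular}
Suppose $X$ is regular and connected. Then $\fm_x/\fm_x^2\to\Omega_X\otimes\kappa(x)$ is injective for every $x\in X$. For all large $\lambda$ and all $x\in X$, the following hold.
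\begin{enumerate}
\item $X_\lambda$ is smooth over $k$ of dimension $d_\lambda+\delta(X)$ at $u(x)$.
\item $X_\lambda$ and $S$ are Tor-independent over $S_\lambda$.
\item The first map in \eqref{eq:cotangent} is injective after tensoring with $\kappa(x)$.
\end{enumerate}
Moreover, $X_\lambda$ is smooth of this dimension near $S$, and $u^*\omega_{X_\lambda}\simeq\omega_{X/S}\otimes a^*u^*\omega_{S_\lambda}$.
\end{lemma}
\begin{proof}
First let $x$ be a point of $P=\bA^n_S$ over $s$. An element of $\fm_x/\fm_x^2$ with zero differential in $\Omega_P\otimes\kappa(x)$ vanishes in the cotangent space of the fiber, because $\kappa(x)/\kappa(s)$ is separable. It thus comes from $\fm_s/\fm_s^2\otimes\kappa(x)$, and is zero by Definition \ref{def:jac}.

Cover $X$ by finitely many open sets, each of which is open in some $V(f_1,\dots,f_c)\subseteq P$, where the $f_i$ are part of a regular system of parameters at each point of the open set. Then $\delta(X)=n-c$. The previous paragraph gives the first assertion, and shows that the $df_i$ are independent in $\Omega_P\otimes\kappa(x)$.

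For large $\lambda$, these presentations descend to presentations of $X_\lambda$ by polynomials $f_{i,\lambda}$. The differentials $df_{i,\lambda}$ over $k$ pull back to the $df_i$, so they are independent at $u(x)$. This proves $(i)$. Both $(f_{i,\lambda})$ and $(f_i)$ are regular sequences at the points in question, so the Koszul resolution gives $(ii)$. It also shows that the relative cotangent complex commutes with this base change, and taking determinants gives the formula for $\omega$. Suppose $\xi$ is in the kernel in $(iii)$. Then $a^*\xi=\sum c_i\,df_{i,\lambda}$ on $\bA^n_{S_\lambda}$ and $u^*\xi=0$. Pulling back gives $\sum c_i\,df_i=0$. Hence all $c_i$ vanish, and $\xi=0$.

Every point of $X_\lambda$ over $u(S)$ is the image of a point of $X$. If $X$ is proper over $S$, the locus where $(i)$ fails therefore has closed image disjoint from $u(S)$. In general, apply this to a regular compactification of $X$, which exists by Nagata's theorem and \cite{Tem08}.
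\end{proof}

\subsection{Approximating Hodge modules}
The next definition adapts the transversality conditions of microlocal sheaf theory \cite{KS90,SaT17} to the morphisms $S\to S_\lambda$. Covectors are taken at geometric points.

\begin{definition}\label{def:transversal}
Let $C\subseteq T^*S_\lambda$ be a closed conic subset. We say that $C$ \textsl{controls} $M_\lambda$ if, for local closed embeddings of $X_\lambda$ into affine spaces $a\colon\bA^n_{S_\lambda}\to S_\lambda$, we have
\[
 a^*\xi\in\Char(M_\lambda)\implies\xi\in C.
\]
The model $M_\lambda$ is \textsl{transversal} if it is controlled by a set $C$ with the following property: for every geometric point $s\colon\Spec L\to S$, no nonzero $\xi\in C(L)$ over $u(s)$ maps to zero in $\Omega\otimes_AL$.
\end{definition}

Under a closed embedding of smooth varieties, the characteristic variety of a direct image is the preimage of the original one under restriction of covectors. Comparing two embeddings through their product shows that control is independent of the embeddings. If $X_\lambda$ is smooth, it can be tested on $X_\lambda$ itself. Transversality depends only on $M_\lambda$ near $S$, since we may add to $C$ all covectors over a closed set disjoint from $u(S)$. It passes to duals, cones, cohomology modules, and their subquotients.

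\begin{proposition}\label{prop:persist}
Let $M_\lambda$ be transversal, let $\mu\ge\lambda$, and set $e=d_\mu-d_\lambda$. Then $v^*M_\lambda$ is transversal. Near $S$, the map
\begin{equation}\label{eq:purity}
 v^*M_\lambda(e)[2e]\longrightarrow v^!M_\lambda
\end{equation}
is an isomorphism, and $H^{i+e}(v^*M_\lambda)\simeq v^*(H^iM_\lambda)[e]$. If $M_\lambda$ has weights $\le w$ (resp.\ $\ge w$), then so does $v^*M_\lambda$ near $S$.
\end{proposition}
\begin{proof}
Choose $C$ as in Definition \ref{def:transversal}. The set of points of $S_\mu$ at which no nonzero covector of $C$ pulls back to zero is open, as one sees by projectivizing $C$. It contains the image of $S$, and we work over it. There the set $C'$ of pullbacks of covectors in $C$ is closed.

A covector killed by pullback along $\bA^n_{S_\mu}\to\bA^n_{S_\lambda}$ has the form $a^*\xi$ with $v^*\xi=0$. This morphism is therefore non-characteristic for $M_\lambda$, and (H3) gives the two isomorphisms. The claim about weights follows from \eqref{eq:purity}, since $v^*$ does not increase weights and $v^!$ does not decrease them.

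By (H3), a covector in $\Char(v^*M_\lambda)$ is the pullback of some $\eta\in\Char(M_\lambda)$. If it vanishes on the fibers over $S_\mu$, then $\eta$ vanishes on the fibers over $S_\lambda$. Thus $C'$ controls $v^*M_\lambda$. Finally, if $v^*\xi\in C'$ maps to zero on $S$, then so does $\xi$, and hence $\xi=0$.
\end{proof}

\begin{theorem}\label{thm:transversal}
For every $X$ of finite type over $S$ and every $M\in D(X)$, the model $M_\lambda$ is transversal for all large $\lambda$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:persist}, it suffices to find one transversal model.

\step{1}{Reduction to normal crossings.}
Morphisms descend to models, so the objects satisfying the theorem form a triangulated subcategory. They are stable under restriction to open subsets. By Nagata's theorem and extension by zero, we may thus assume that $X$ is proper over $S$.

They are also stable under projective direct images. Indeed, a projective morphism is locally a closed immersion followed by a projection $\pi$ with fiber $\PP^N$. A covector in $\Char(\pi_*M_\lambda)$ pulls back into $\Char(M_\lambda)$ at some point of the fiber \cite[Proposition 5.4.4]{KS90}. Any set controlling $M_\lambda$ therefore controls $\pi_*M_\lambda$.

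By Lemma \ref{lem:generate}, we may now assume that $X$ is regular, connected, and proper over $S$, and that $M=j_!L$, where $L$ is lisse on the complement of a simple normal crossings divisor $\sum E_i$.

\step{2}{Conclusion of proof.}
Apply Lemma \ref{lem:regular} to the components of all intersections $E_I=\bigcap_{i\in I}E_i$, including $E_\emptyset=X$. For large $\lambda$ and near $S$, the scheme $X_\lambda$ is smooth and proper over $S_\lambda$ in the following sense: it is smooth over $k$, and $X_\lambda\to S_\lambda$ is proper. Moreover, $\sum E_{i,\lambda}$ has simple normal crossings, and $M_\lambda$ is the extension by zero of a lisse object. Hence $\Char(M_\lambda)$ lies in the union of the conormal bundles of the $E_{I,\lambda}$. It follows that $M_\lambda$ is controlled by
\[
 C=\bigcup_I\bigl\{\xi\in T^*_tS_\lambda : \xi\text{ pulls back to zero on }E_{I,\lambda}\text{ at some point over }t\bigr\}.
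\]
This set is conic, and it is closed by properness. Suppose that $\xi\in C$ lies over $u(s)$ for a geometric point $s$ of $S$, and that $u^*\xi=0$. The point in the definition of $C$, together with $s$, gives a geometric point of $E_I=E_{I,\lambda}\times_{S_\lambda}S$. Lemma \ref{lem:regular}$(iii)$ at this point shows that $\xi=0$.
\end{proof}

\section{Hodge modules over a regular base}\label{sec:base}

We keep Setup \ref{setup}. Until \S\ref{sec:van}, we take $\Omega=\Omega_{A/k}$. Transversality for any Jacobian module implies transversality for this one.

\begin{proposition}\label{prop:direct}
Let $f\colon X\to Y$ be a morphism of schemes of finite type over $S$, and let $M\in D(X)$. For large $\lambda$, both $M_\lambda$ and $f_{\lambda*}M_\lambda$ are transversal. Whenever they are, the base change maps
\[
 v^*f_{\lambda*}M_\lambda\longrightarrow f_{\mu*}v^*M_\lambda
\]
are isomorphisms near $S$ for all $\mu\ge\lambda$, and $u^*f_{\lambda*}M_\lambda$ represents $\Hom(f^*-,M)$. In particular, $f^*$ has a right adjoint $f_*$.
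\end{proposition}
\begin{proof}
Choose $\alpha$ with $M_\alpha$ transversal. For $\lambda\ge\alpha$, the isomorphism \eqref{eq:purity} identifies $\DD M_\lambda$ near $S$ with a twist and shift of the pullback of $\DD M_\alpha$. By base change, $\DD f_{\lambda*}M_\lambda=f_{\lambda!}\DD M_\lambda$ is then a twist and shift of the pullback of $f_{\alpha!}\DD M_\alpha$ near $S$. This is transversal for large $\lambda$ by Theorem \ref{thm:transversal}.

The maps \eqref{eq:purity} for $M_\lambda$ and $f_{\lambda*}M_\lambda$ identify the base change map with the isomorphism $v^!f_{\lambda*}\simeq f_{\mu*}v^!$, up to twist and shift. Finally,
\[
 \Hom(f^*N,M)=\varinjlim_\mu\Hom(N_\mu,f_{\mu*}M_\mu)=\Hom(N,u^*f_{\lambda*}M_\lambda).\qedhere
\]
\end{proof}

The triangle $i_*i^!\to\mathrm{id}\to j_*j^*$ now shows that $\iota^!$ exists for every immersion $\iota$, and that it is also computed on models for large $\lambda$.

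\begin{definition}\label{def:classes}
We write $M\in D^{\le0}(X)$ (resp.\ $D^{\ge0}(X)$) if, for all large $\lambda$, the complex $M_\lambda[d_\lambda]$ lies in degrees $\le0$ (resp.\ $\ge0$) near $S$. We write $M\in D_{\le w}(X)$ (resp.\ $D_{\ge w}(X)$) if, for all large $\lambda$, the complex $M_\lambda$ has weights $\le w$ (resp.\ $\ge w$) near $S$. Objects of $D_{\le w}\cap D_{\ge w}$ are \textsl{pure of weight $w$}.
\end{definition}

By Proposition \ref{prop:persist}, it is enough to verify any of these conditions on one transversal model.

\begin{proposition}\label{prop:special}
On schemes of finite type over $S$, the following hold.
\begin{enumerate}
\item $(D^{\le0},D^{\ge0})$ is a bounded $t$-structure, and all four classes are stable under extensions.
\item $\Hom(D_{\le w},D_{\ge w+1})=0$.
\item $M\in D_{\le w}$ if and only if $H^iM\in D_{\le w+i}$ for all $i$. In the heart, $D_{\le w}$ is stable under subquotients. The same statements hold for $D_{\ge w}$.
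\item Objects of the heart have finite filtrations with pure quotients.
\item $f^*$ and $f_!$ preserve $D_{\le w}$, and $f_*$ preserves $D_{\ge w}$. For an immersion $\iota$, the functors $\iota^*$ and $\iota_!$ preserve $D^{\le0}$, while $\iota^!$ and $\iota_*$ preserve $D^{\ge0}$ and $D_{\ge w}$.
\item Affine direct images are right $t$-exact, and relative hard Lefschetz holds for pure objects of the heart.
\end{enumerate}
\end{proposition}
\begin{proof}
The orthogonality in $(i)$ and $(ii)$ holds near $S$ on all large models, hence in the colimit. Truncations and steps of the weight filtration of a transversal model are transversal. They supply the truncation triangles and prove $(iv)$. In particular, $H^{i+d_\lambda}(M_\lambda)[-d_\lambda]$ is a model of $H^iM$ for large $\lambda$.

Distinguished triangles descend to models. A short exact sequence in the heart therefore gives, for all large $\lambda$ and after the shift by $d_\lambda$, a short exact sequence of Hodge modules near $S$. Affineness, properness, and relative ampleness also descend. The remaining assertions now follow from (H1), (H2), and Proposition \ref{prop:direct}.
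\end{proof}

\begin{lemma}\label{lem:regularbase}
Let $g\colon S'=\Spec A'\to S$ be a regular morphism, where $A'$ is an excellent regular domain. Then $g^*$ commutes with $f_*$ and preserves the four classes of Definition \ref{def:classes}.
\end{lemma}
\begin{proof}
Each $S_\lambda$ is also an index for $S'$. By Popescu's theorem, $\Omega_{A/k}\otimes A'\to\Omega_{A'/k}$ is a filtered colimit of split injections, so it is injective on all fibers. A model transversal for $S$ is thus transversal for $S'$. Both assertions can be checked on such models.
\end{proof}

We next remove the dependence on $A$. For a field $\kappa$, define the four classes in $D(\Spec\kappa)$ by taking $A=\kappa$. For a point $x\in X$ with closure $\iota\colon\overline{\{x\}}\to X$, let $M_x$ and $M^x$ be the restrictions of $\iota^*M$ and $\iota^!M$ to $\Spec\kappa(x)$.

\begin{lemma}\label{lem:pointwise}
For $X$ of finite type over $S$, the four classes are given by the following conditions at all $x\in X$:
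\begin{equation}\label{eq:pointwise}
\begin{aligned}
 D^{\le0}&:\ M_x\in D^{\le-\delta(x)},&\qquad D^{\ge0}&:\ M^x\in D^{\ge-\delta(x)},\\
 D_{\le w}&:\ M_x\in D_{\le w},& D_{\ge w}&:\ M^x\in D_{\ge w}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{prop:special}$(i)$ and $(v)$, membership can be tested on any stratification, using $\iota^*$ for the left column and $\iota^!$ for the right. Noetherian induction gives a stratification by connected regular affine schemes on which these restrictions are lisse. We can arrange that any given point is the generic point of a stratum.

It remains to compare a lisse object on such a stratum $U$ with its restriction to the generic point $x$. For large $\lambda$, it comes from a complex of variations on $U_\lambda$, which is smooth of dimension $d_\lambda+\delta(x)$ near $S$. An affine neighborhood of the image of $x$ is then also a transversal model for the field $\kappa(x)$. In both theories, the conditions are read from the degrees and weights of a fiber of this complex of variations. These are locally constant and unchanged by pullback. The degree conventions differ by $\delta(x)$, as claimed.
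\end{proof}

\section{Hodge modules on excellent schemes}

\subsection{The six operations}
We first record two formal facts. Let $G\colon D(X)\to\mathcal C$ be an exact functor of triangulated categories. The objects $N$ for which $\Hom(G-,N)$ is representable form a triangulated subcategory. To see this, take the cone of a morphism of representing objects, complete the counits to a morphism of triangles, and apply the five lemma. The same argument applies to the variable $M$ in $\Hom(M\otimes-,N)$.

Second, representability is local on $X$. Suppose that $X=U_1\cup U_2$ and that $T_i$ represents $\Hom(Gj_{i!}-,N)$. The restrictions of the $T_i$ to $U_1\cap U_2$ represent the same functor, so they are identified with one object $T_{12}$. Let $T$ be the cone of the difference map $j_{12!}T_{12}\to j_{1!}T_1\oplus j_{2!}T_2$. The counits extend to a morphism $GT\to N$. The resulting map $\Hom(-,T)\to\Hom(G-,N)$ is an isomorphism on objects extended by zero from $U_1$ or $U_2$, and these generate $D(X)$.

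\begin{proposition}\label{prop:six}
For morphisms of finite type between excellent schemes, the adjoints $f_*$, $f^!$, and $\HHom$ exist. The functor $f_*$, and $\iota^!$ for an immersion $\iota$, commute with base change along regular morphisms of excellent schemes.
\end{proposition}
\begin{proof}
For $f_*$, Nagata's theorem reduces us to an open immersion $j\colon U\to X$. Lemma \ref{lem:generate}, applied on $X$, shows that $D(U)$ is generated by direct images from $\pi^{-1}(U)$, where $\pi\colon Y\to X$ is projective and $Y$ is regular. Proper direct images commute with base change, so we may assume that $X$ is regular. Existence and base change are local questions, and they follow from Proposition \ref{prop:direct} and Lemma \ref{lem:regularbase}.

The localization triangle gives both assertions for $\iota^!$. Locally on its source, $f$ is an immersion followed by the projection from an affine space, so $f^!$ exists. By Lemma \ref{lem:generate}, it suffices to construct $\HHom(\iota_!L,N)$ for $L$ lisse and $\iota$ an immersion. The projection formula shows that it is $\iota_*(L^\vee\otimes\iota^!N)$.
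\end{proof}

\subsection{The perverse $t$-structure and weights}
For an excellent scheme with a dimension function, we take \eqref{eq:pointwise} as the definition of the four classes.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part $(i)$ is Proposition \ref{prop:six}. We prove the rest in four steps.

\step{1}{The $t$-structure and orthogonality.}
Choose a nonempty connected regular affine open subset $j\colon U\to X_{\mathrm{red}}$, with complement $i\colon Z\to X$. The conditions \eqref{eq:pointwise} define a bounded $t$-structure on $U$ by \S\ref{sec:base}, and on $Z$ by Noetherian induction. On $X$ they describe the glued $t$-structure of \cite[1.4.10]{BBD}. If $M\in D_{\le w}$ and $N\in D_{\ge w+1}$, the same induction gives $\Hom(j^*M,j^*N)=\Hom(i^*M,i^!N)=0$. Hence
\begin{equation}\label{eq:orth}
 \Hom(D_{\le w},D_{\ge w+1})=0.
\end{equation}

\step{2}{Completion.}
Let $g\colon X'\to X$ be a regular morphism of excellent schemes with dimension functions, and suppose that $\delta(x')=\delta(g(x'))$ at generic points of fibers. Then $g^*$ preserves the four classes. Indeed, it commutes with $\iota^*$ and $\iota^!$, so we may stratify $X$ by regular affine schemes and apply Lemma \ref{lem:regularbase} locally on $X'$.

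This applies to $g_x\colon\Spec\hat\cO_{X,x}\to X$ with $\delta(x')=\delta(x)+\dim\overline{\{x'\}}$, since excellent local domains have equidimensional completions. It also applies to base changes of $g_x$. The closed stalk and costalk of $g_x^*M$ are $M_x$ and $M^x$. The functors $g_x^*$ therefore jointly detect the four classes. They detect isomorphisms as well, since the $t$-structure is bounded.

By Cohen's theorem, $\hat\cO_{X,x}$ is a quotient of an excellent regular domain. Thus Proposition \ref{prop:special}$(iii)$ and $(vi)$ hold over $X$, as do the weight estimates for $f_!$ and $f_*$. The estimate for $f^*$ follows from \eqref{eq:pointwise} and Lemma \ref{lem:regularbase} for field extensions. For $f^!$, factor $f$ locally into an immersion and a smooth morphism.

\step{3}{Finite length and simple objects.}
Given $M\in\MHM(X)$, choose $U$ as in Step 1 with $M|_U$ lisse. A subobject of $M|_U$ comes from a submodule of a variation on a smooth model, so it is lisse. The length of $M|_U$ is therefore at most its rank. As in \cite[1.4.26 and 4.3.1]{BBD}, the object $M$ is a successive extension of objects supported on $Z$ and of the simple objects $j_{!*}L$, where $L$ runs over the constituents of $M|_U$. Noetherian induction gives finite length.

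A simple object is thus the intermediate extension of a simple lisse object on a regular dense open subset of its support, and it stays simple on smaller open subsets. The heart for a field $\kappa(x)$ is the colimit of the hearts for the nonempty open subsets of $\overline{\{x\}}$, up to shift. This gives the classification in $(ii)$.

\step{4}{Weights.}
A simple object $L$ on $U$ is pure, say of weight $w$, by Proposition \ref{prop:special}$(iv)$. The object $j_{!*}L$ is a quotient of $H^0j_!L\in D_{\le w}$ and a subobject of $H^0j_*L\in D_{\ge w}$, so it is pure by Step 2. Hence all simple objects are pure.

By \eqref{eq:orth}, we have $\Ext^1(M,N)=0$ whenever $M$ and $N$ are pure objects of the heart of weights $w\le w'$. This gives semisimplicity. It also allows us to reorder a composition series by increasing weight, which produces the weight filtration (see \cite[5.3.5 and 5.3.6]{BBD}). Uniqueness and strictness follow because weight conditions pass to subquotients. If $T$ is a pure complex of weight $w$, then so are its truncations, and \eqref{eq:orth} kills the connecting maps $H^i(T)[-i]\to(\tau_{<i}T)[1]$. Thus $T$ splits, and this applies to $T=f_*M$ in $(iv)$. Finally, the claim about $\QQ_X[\delta(X)]$ is local and follows from Definition \ref{def:classes}.
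\end{proof}

\section{The Hodge filtration}

\begin{proof}[Proof of Theorem \ref{thm:B}]
First suppose that $X=S$ is affine. Choose a transversal model with $M_\lambda[d_\lambda]\in\MHM(S_\lambda)$, and let $(\sM_\lambda,F)$ be its filtered module. Define
\begin{equation}\label{eq:filtration}
 \sM=u^*\sM_\lambda,\qquad F_p\sM=u^*F_p\sM_\lambda,
\end{equation}
with the pullback connection. Each transition morphism $S_\mu\to S_\lambda$ is non-characteristic near $S$. By (H3), the definition is therefore independent of the model and functorial in $M$. Since Tor commutes with filtered colimits, (H3) also gives
\begin{equation}\label{eq:tor}
 \LL u^*\gr^F_p\sM_\lambda=u^*\gr^F_p\sM_\lambda.
\end{equation}
The same then holds for $F_p\sM_\lambda$ and for $\sM_\lambda$. In particular, the $F_p\sM$ are coherent subsheaves of $\sM$. Short exact sequences come from transversal models, so \eqref{eq:tor} gives exactness. This proves $(i)$.

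For $p\gg0$, the coherent sheaf $F_p\sM_\lambda$ has the same support as $M_\lambda$. Hence $\sM$ has the same support as $M$, and the exact functor $M\mapsto\sM$ is faithful. Transversal models remain transversal under regular base change, by the proof of Lemma \ref{lem:regularbase}. The construction thus commutes with regular morphisms. In particular it glues over an affine cover of a general $X$, and $(ii)$ holds.

We note that \eqref{eq:filtration} and \eqref{eq:tor} also hold for any regular $X$ of finite type over $S$, with $\lambda$ large and $X_\lambda$ in place of $S_\lambda$. In fact, for any Jacobian module for which $M_\lambda$ is transversal,
\begin{equation}\label{eq:nonchar}
 \text{no nonzero covector in $\Char(M_\lambda)$ maps to zero in a geometric fiber of $\Omega_X$.}
\end{equation}
Indeed, by \eqref{eq:cotangent} such a covector equals $a^*\xi$ with $u^*\xi=0$. Then $\xi$ lies in the controlling set, so $\xi=0$. Thus affine open subsets of $X_\lambda$ give transversal models for affine open subsets of $X$.

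For $(iii)$, work locally and choose $\lambda$ such that $M_\lambda$ and $\iota_{\lambda*}\iota_\lambda^!M_\lambda$ are transversal. The \v Cech description of local cohomology gives a canonical isomorphism $\LL u^*\RR\Gamma_{Z_\lambda}\sM_\lambda\simeq\RR\Gamma_Z\sM$ of complexes of sheaves. The sheaves $\sH^q_{Z_\lambda}(\sM_\lambda)$ underlie transversal Hodge modules, so they have no higher Tor with $\cO_X$. Taking cohomology proves $(iii)$.

For $(iv)$, take $S=Y$, and choose $\lambda$ large enough that $f_\lambda$ is smooth and projective and $f_{\lambda*}M_\lambda$ is transversal. The formula holds on the model. Compute the direct image there by a \v Cech complex, which is linear over $S_\lambda$. Its terms and its cohomology modules are Tor-independent of $A$ by \eqref{eq:tor}. Its cohomology therefore commutes with base change to $A$.
\end{proof}

\part{Vanishing theorems and applications}

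\section{Saito's vanishing theorem}\label{sec:van}

We first prove Theorem \ref{thm:C} over a regular base, for an arbitrary Jacobian module.

\begin{theorem}\label{thm:van}
In Setup \ref{setup}, fix a Jacobian module $\Omega$. Let $f\colon X\to S$ be projective, with $X$ regular and connected. Let $\sL$ be ample and let $M\in\MHM(X)$.
\begin{enumerate}
\item If $A$ is local and $Z$ is the closed fiber, then $H^q_Z(X,K_p(M,\Omega_X)\otimes\sL^{-1})=0$ for $q<\dim X$.
\item If $F_{p-1}\sM=0$, then $H^q(X,\omega_{X/S}\otimes F_p\sM\otimes\sL)=0$ for $q>0$.
\item If $\Omega$ is finitely generated, then $H^q(X,K_p(M,\Omega_X)\otimes\sL)=0$ for $q>\rk\Omega_X$. If moreover $f_*M\in D^{\le0}(S)$, the same holds with $\cO_X$ in place of $\sL$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\lambda$ so large that Lemma \ref{lem:regular} applies, $\sL$ descends to a relatively ample $\sL_\lambda$ on a projective model, and $M_\lambda[d_\lambda]$ is a transversal Hodge module. We work near $S$. Set $d=d_\lambda$ and $m=\dim X_\lambda$, and let $P_p$ be the pullback to $X$ of the graded de Rham complex $K_p$ of this module. By \eqref{eq:tor}, it agrees with the derived pullback, so it is a perfect complex.

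\step{1}{Vanishing for $P_p$.}
By Lemma \ref{lem:regular}$(ii)$, we have $\RR f_*\LL u^*\simeq\LL u^*\RR f_{\lambda*}$. Since $\LL u^*$ is right $t$-exact, Lemma \ref{lem:relsaito} gives
\begin{equation}\label{eq:upper}
 H^q(X,P_p\otimes\sL)=0\quad\text{for }q>m.
\end{equation}
If $f_*M\in D^{\le0}$, enlarge $\lambda$ so that $f_{\lambda*}M_\lambda[d]$ lies in degrees $\le0$ near $S$. Compatibility with direct images in (H4) then gives \eqref{eq:upper} with $\cO_X$ in place of $\sL$.

If $F_{p-1}\sM=0$, then $F_{p-1}\sM_\lambda$ vanishes along the image of $X$. In this case $P_{p-m}=u^*\omega_{X_\lambda}\otimes F_p\sM[-m]$, and $(ii)$ follows from \eqref{eq:upper} and Lemma \ref{lem:regular}.

By duality in (H4), the complex $K_p^\vee\otimes\omega_{X_\lambda}$ has the form $\gr^F_{p'}\DR$ for the dual Hodge module. The same base change argument gives $H^q(X,P_p^\vee\otimes\omega_{X/S}\otimes\sL)=0$ for $q>0$. Suppose now that $A$ is local. Grothendieck duality and local duality identify $H^q_Z(X,P)$, for $P$ perfect, with the Matlis dual of $H^{\dim X-q}(X,P^\vee\otimes\omega_{X/S})$. This is Lipman's duality \cite[p.~188]{Lip78}, used in the same way in \cite{Mur21}. We obtain
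\begin{equation}\label{eq:lower}
 H^q_Z(X,P_p\otimes\sL^{-1})=0\quad\text{for }q<\dim X.
\end{equation}

\step{2}{The Koszul filtration.}
Write $G=\gr^F\sM$. The connection on the model induces a linear map $\theta\colon G\to u^*\Omega_{X_\lambda/k}\otimes G$ of degree one with $\theta\wedge\theta=0$. Any linear map $u^*\Omega_{X_\lambda/k}\to\sE$ therefore gives complexes $K_p(\sE)$, with terms $\ext^i\sE\otimes G_{p+i}$ and differential $\theta\wedge-$. For $\sE=\Omega_X$ these are the complexes in the statement.

Let $N=u^*\Omega_{S_\lambda/k}$, a projective $A$-module of rank $d$. Consider a factorization $N\to E\to\Omega$ through a finitely generated projective module, and define $\sE$ by the sequence
\[
 0\longrightarrow f^*N\longrightarrow\sB=u^*\Omega_{X_\lambda/k}\oplus f^*E\longrightarrow\sE\longrightarrow0,
\]
as in \eqref{eq:cotangent}. By Lemma \ref{lem:regular}$(iii)$, this is an exact sequence of vector bundles. If $\Omega$ is finitely generated, we can take $E=\Omega$ and $\sE=\Omega_X$. In general, Lazard's theorem writes $\Omega$ as a filtered colimit of such modules $E$, and $K_p(\Omega_X)$ is the colimit of the $K_p(\sE)$.

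Since $\theta$ takes values in the first summand of $\sB$, we have
\begin{equation}\label{eq:sum}
 K_p(\sB)=\bigoplus_j{\ext^j}E\otimes_AP_{p+j}[-j].
\end{equation}
On the other hand, the subsheaves $\ext^jf^*N\wedge\ext^{i-j}\sB$ of $\ext^i\sB$ give a decreasing filtration of $K_p(\sB)$ by subcomplexes, with graded pieces
\begin{equation}\label{eq:pieces}
 {\ext^j}N\otimes_AK_{p+j}(\sE)[-j],\qquad0\le j\le d.
\end{equation}
The factors $\ext^jE$ and $\ext^jN$ are projective over $A$, so they can be moved outside cohomology and local cohomology.

\step{3}{Proof of $(iii)$.}
Take $E=\Omega$, and set $n=\rk\Omega_X=m+\rk E-d$. Throughout this step, we tensor all complexes with $\sL$, or with $\cO_X$ in the second case of $(iii)$. By \eqref{eq:upper} and \eqref{eq:sum}, the hypercohomology of $K_p(\sB)$ vanishes in degrees $>n+d$.

We use ascending induction on $p$, which starts because $K_p(\sE)=0$ for $p\ll0$. Suppose the claim holds for all indices less than $p+d$. The piece $j=d$ of \eqref{eq:pieces} is a subcomplex of $K_p(\sB)$. The quotient is filtered by the pieces with $j<d$, so its hypercohomology vanishes in degrees $>n+d-1$. The hypercohomology of $\det N\otimes K_{p+d}(\sE)[-d]$ thus vanishes in degrees $>n+d$. This is the claim for $p+d$.

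\step{4}{Proof of $(i)$.}
Local cohomology commutes with the colimit in Step 2, so it suffices to treat one $\sE$. We first show that $K_p(\sE)$ is acyclic for $p\gg0$. The graded sheaf $G$ is coherent on $X\times_{X_\lambda}T^*X_\lambda$ and is supported on the preimage of $\Char(M_\lambda)$. The map to $\Omega_X$ factors through $\sE$. By \eqref{eq:nonchar}, the quotient $G/\sE^\vee G$ is therefore supported on the zero section, and so has only finitely many nonzero graded pieces. Hence $G$ is finitely generated over $\operatorname{Sym}\sE^\vee$. Its Koszul cohomology is finitely generated and annihilated by $\sE^\vee$, so it lives in finitely many internal degrees. The $K_p(\sE)$ are the homogeneous parts of this Koszul complex, which proves acyclicity.

Now tensor all complexes with $\sL^{-1}$ and use descending induction on $p$. By \eqref{eq:lower} and \eqref{eq:sum}, the local cohomology of $K_p(\sB)$ vanishes in degrees $<\dim X$. The kernel of the surjection $K_p(\sB)\to K_p(\sE)$ is filtered by the pieces \eqref{eq:pieces} with $j\ge1$. By induction, its local cohomology vanishes in degrees $<\dim X+1$. The long exact sequence gives the claim for $p$.
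\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Part $(iii)$ is local on $Y$, so we may embed $Y$ as a closed subscheme of an affine space over the given regular ring. By Lemma \ref{lem:regular}, this affine space inherits a finitely generated Jacobian module, and it induces the same $\Omega_X$. Theorem \ref{thm:van}$(iii)$ applies.

For the other parts, set $R=\cO_{Y,y}$ and $\hat X=X_y\otimes_R\hat R$. The morphism $g\colon\hat X\to X$ is regular. Thus $\hat X$ is regular, and $g^*$ commutes with the Hodge filtration. By Cohen's theorem, $\hat X$ is projective over a complete regular local ring. The dimension formula shows that all closed points of $X_y$ have the same codimension, so each component of $\hat X$ has dimension $\dim X_y$. Part $(ii)$ now follows from Theorem \ref{thm:van}$(ii)$ by faithfully flat base change.

For $(i)$, Popescu's theorem gives an exact sequence of flat modules
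\begin{equation}\label{eq:completion}
 0\longrightarrow g^*\Omega_{X/k}\longrightarrow\Omega_{\hat X/k}\longrightarrow\Omega_{\hat R/R}\otimes_{\hat R}\cO_{\hat X}\longrightarrow0.
\end{equation}
It induces an exhaustive increasing filtration of $K_p(g^*M)$, finite in each degree, with pieces $\Omega^j_{\hat R/R}\otimes_{\hat R}g^*K_{p+j}(M)[-j]$ for $j\ge0$. Tensor with $\sL^{-1}$. If the groups in $(i)$ are not zero in all degrees, let $q$ be the least degree in which one of them is nonzero, as $p$ varies. The pieces with $j\ge1$ then have no local cohomology in degrees $\le q$. The nonzero group, tensored with $\hat R$, is therefore isomorphic to the corresponding group for $K_p(g^*M)$. Theorem \ref{thm:van}$(i)$ gives $q\ge\dim X_y$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Akizuki--Nakano and Steenbrink vanishing}
For the constant Hodge module, we have $K_{-p}=\Omega^p_{X/k}[-p]$. Theorem \ref{thm:C}$(i)$ thus says that, over any excellent base,
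\[
 H^q_{f^{-1}(y)}\bigl(X_y,\Omega^p_{X/k}\otimes\sL^{-1}\bigr)=0\quad\text{for }p+q<\dim X_y.
\]
With differentials of finite rank, we recover the classical form of the theorems of \cite{AN54,Ste85}.

\begin{corollary}\label{cor:nakano}
In the situation of Theorem \ref{thm:C}$(iii)$, let $E$ be a simple normal crossings divisor on $X$, possibly empty, and set $U=X-E$. For $p+q>\rk\Omega_X$, the following hold.
\begin{enumerate}
\item $R^qf_*(\Omega_X^p(\log E)\otimes\sL)=0$ and $R^qf_*(\Omega^p_X(\log E)(-E)\otimes\sL)=0$.
\item If $U\to Y$ is an immersion, then $R^qf_*(\Omega^p_X(\log E)(-E))=0$.
\item If $U\to Y$ is affine, then $R^qf_*\Omega^p_X(\log E)=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $j\colon U\to X$ be the inclusion, and set $M_*=j_*\QQ_U[\delta(X)]$ and $M_!=j_!\QQ_U[\delta(X)]$. By Lemma \ref{lem:regular}, the differentials of local equations $x_1,\dots,x_r$ for the branches of $E$ are part of a local basis of $\Omega_X$. Locally, the morphism $u=(x_1,\dots,x_r)$ to $\bA^r_k$ is therefore non-characteristic for every Hodge module, and $\Omega_X=u^*\Omega_{\bA^r/k}\oplus\Omega'$. By Proposition \ref{prop:direct}, the objects $M_*$ and $M_!$ are pulled back from those for the coordinate divisor. In particular, they lie in $\MHM(X)$.

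The computation on $\bA^r$ \cite[3.11]{Sai90}, together with \eqref{eq:tor} and the direct sum decomposition as in \eqref{eq:sum}, gives
\[
 K_{-p}(M_*,\Omega_X)\simeq\Omega^p_X(\log E)[-p],\qquad K_{-p}(M_!,\Omega_X)\simeq\Omega^p_X(\log E)(-E)[-p].
\]
These identifications glue. Indeed, they identify the only cohomology sheaf with the usual subsheaf of $\Omega^p_X\otimes F_0$, where $F_0$ is $\cO_X(E)$ for $M_*$ and $\cO_X$ for $M_!$. Theorem \ref{thm:C}$(iii)$ now gives $(i)$. In $(ii)$ and $(iii)$, the objects $f_*M_!$ and $f_*M_*$ respectively lie in $D^{\le0}$ by Proposition \ref{prop:special}. Embed $Y$ locally in an affine space and apply the second assertion of Theorem \ref{thm:van}$(iii)$.
\end{proof}

If $Y$ is the spectrum of a quotient of a power series ring or a Tate algebra, with continuous differentials, then $\rk\Omega_X=\dim X$. By relative GAGA \cite{Kop74}, the corollary therefore also applies to projective morphisms from smooth rigid analytic spaces to affinoids in characteristic zero.

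\subsection{Local cohomology}

\begin{corollary}\label{cor:lc}
Let $R$ be an excellent regular $\QQ$-algebra, and let $I_1,\dots,I_r$ be ideals. Then $H^{q_1}_{I_1}\cdots H^{q_r}_{I_r}(R)$ underlies a mixed Hodge module. It has a canonical Hodge filtration by finitely generated submodules, a finite weight filtration, and finitely many associated primes.
\end{corollary}
\begin{proof}
We may assume that $R$ is a domain. All claims but the last follow from Theorems \ref{thm:A} and \ref{thm:B}. Let $x$ be an associated point of the sheaf $\sM$ underlying some $M$, and let $\iota\colon Z\to\Spec R$ be its closure. Then $\sH^0_Z(\sM)$ is nonzero at $x$. The subobject $H^0(\iota_*\iota^!M)$ of $M$ thus has a simple constituent with support exactly $Z$. Since $M$ has finite length, there are finitely many such $x$.
\end{proof}

\subsection{Differential forms on rational singularities}
Kebekus and Schnell proved that on a complex variety with rational singularities, every differential form on the smooth locus extends to any resolution \cite[Corollary 1.8]{KS21}. Transversal approximation carries this over to excellent schemes.

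\begin{theorem}\label{thm:ext}
Let $Y$ be an integral excellent scheme with rational singularities, and let $f\colon X\to Y$ be a projective birational morphism with $X$ regular. For every $p$, every section of $\Omega^p_{Y/k}$ over the regular locus of $Y$ extends to a section of $\Omega^p_{X/k}$ over $X$.
\end{theorem}
\begin{proof}
By \eqref{eq:completion}, the map $g^*\Omega^p_{X/k}\to\Omega^p_{\hat X/k}$ is injective with flat cokernel. Regularity of a rational form can therefore be checked after completing the local rings of $Y$. We may thus assume that $Y$ is closed in a scheme $S$ as in Setup \ref{setup}. Since $Y$ is normal, $f$ is an isomorphism outside a closed subset $Z\subseteq Y$ of codimension at least two. Let $\alpha$ be the given form on $U=f^{-1}(Y-Z)$.

Choose $\lambda$ large and work near $S$. By Lemma \ref{lem:regular}, the model $X_\lambda$ is smooth of dimension $m=d_\lambda+\delta(X)$ and is Tor-independent of $S$. Let $T$ be the cone of $\cO_{S_\lambda}\to\RR f_{\lambda*}\cO_{X_\lambda}$. Since $\RR f_*\cO_X=\cO_Y$, the complex $\LL u^*T$ lies in negative degrees. Nakayama's lemma, applied to the top cohomology at each point of $u(S)$, shows that $T$ lies in negative degrees near $S$. Hence $\RR f_{\lambda*}\cO_{X_\lambda}=\cO_{Y_\lambda}$, where $Y_\lambda$ is the image of $X_\lambda$ in $S_\lambda$.

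Resolve the irreducible components of $Z$ and of $f^{-1}(Z)$, and apply Lemma \ref{lem:regular} to these resolutions. After enlarging $\lambda$, their models surject onto $Z_\lambda$ and $f_\lambda^{-1}(Z_\lambda)$, so these sets have dimensions at most $m-2$ and $m-1$ near $S$. We may also assume that $f_\lambda$ is a closed immersion over $S_\lambda-Z_\lambda$, and that $\alpha$ comes from a form $\alpha_\lambda$ on $U_\lambda\simeq Y_\lambda-Z_\lambda$. Then $X_\lambda\to Y_\lambda$ is a resolution, and $Y_\lambda$ has rational singularities. The form $\alpha_\lambda$ extends across $Z_\lambda$ to the smooth locus of $Y_\lambda$, and then to $X_\lambda$ by the theorem of Kebekus and Schnell. Its pullback to $X$ extends $\alpha$.
\end{proof}

By Murayama's version of Boutot's theorem \cite[Theorem C]{Mur21}, this applies to every excellent domain that is a cyclically pure subring of a regular $\QQ$-algebra.

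\end{document}
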